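\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}
\setlist[enumerate]{leftmargin=*,label={\rm(\arabic*)}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\Nm}{\mathrm N}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fp}{\mathfrak p}

\title[Computing ternary representations]{Computing representations by ternary quadratic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that representations by any fixed positive definite ternary quadratic polynomial can be found in randomized polynomial time outside finitely many square classes. Inside these classes a factorization suffices, and for sums of three $14$-gonal numbers a representation can reveal one. We also give a quantum polynomial-time algorithm for representing $n$ by polynomials with coefficients as large as $\exp(c\sqrt{\log n})$.
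\end{abstract}
\maketitle

\section{Introduction}

Let $m\geq3$, and write $p_m(x)=\frac{(m-2)x^2-(m-4)x}{2}$ for the generalized $m$-gonal numbers. Gauss proved that three triangular numbers suffice to represent every natural number. Haensch and Kane \cite{HK} showed that
\[
P_m(x,y,z):=p_m(x)+p_m(y)+p_m(z)
\]
represents every large $n$ when $m\not\equiv2\pmod3$ and $4\nmid m$. Their argument belongs to the theory of Duke and Schulze-Pillot \cite{Duke,DSP}, whose decomposition of theta functions was later extended to all ternary lattice cosets by Kane and Kim \cite{KK}. This theory proves that a representation exists by comparing Fourier coefficients, and it does not say where the representation is. We ask whether one can be found in time polynomial in $\log n$.

\begin{theorem}\label{thm:polygonal}
Fix $m$ with $m\not\equiv2\pmod3$ and $4\nmid m$. There is a randomized algorithm which, for every sufficiently large $n$, finds integers $x,y,z\geq0$ with $P_m(x,y,z)=n$ in expected time $(\log n)^{O(1)}$.
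\end{theorem}

The method applies to every ternary quadratic polynomial with positive definite quadratic part. Completing the square leads to a system
\begin{equation}\label{eqn:main}
Q(x)=n,\qquad x\in\Z^3,\qquad x\equiv a\pmod q,
\end{equation}
where $Q(x)=x^TAx$ and $A$ is a positive definite symmetric integer matrix of determinant $\Delta$. After splitting the residue class, we may assume throughout that $2\Delta\mid q$. Let $n_q$ be the largest divisor of $n$ composed of primes dividing $q$. We call $n$ \emph{exceptional} if $n/n_q$ is a square, that is, if $n\in t\Z^2$ for some $t\mid q$.

\begin{theorem}\label{thm:fixed}
Fix $Q$, $a$, and $q$. There are randomized algorithms which find a solution of \eqref{eqn:main}, whenever one exists, in expected time $(\log 2n)^{O_{Q,q}(1)}$ in each of the following cases.
\begin{enumerate}
\item The integer $n$ is not exceptional.
\item The integer $n$ is arbitrary and its prime factorization is given.
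\end{enumerate}
\end{theorem}

\begin{remarks}\leavevmode
\begin{enumerate}
\item Rabin and Shallit \cite{RS} gave a randomized polynomial-time algorithm for four squares, and one for three squares that depends on conjectures about prime values of polynomials. Their device of choosing one coordinate at random also works heuristically for other fixed forms. Pollack and Schorn \cite{PS} treated three squares under the extended Riemann hypothesis by following Dirichlet's proof. Similarly, under the generalized Riemann hypothesis, Mamah \cite{Mamah} embeds an imaginary quadratic ring of integers into \emph{some} maximal order of a quaternion algebra, without factoring. Constructions of this kind control the genus. Theorem \ref{thm:fixed} controls the class and the congruence condition, and we know of no earlier proof of it, even under the generalized Riemann hypothesis.
\item Our running times rely on the zero-free half-plane for Hecke $L$-functions established in the recent preprints \cite{OAI,Liu}. It is stated as Theorem \ref{thm:zerofree}, and it is the only result from 2026 that we use.
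\end{enumerate}
\end{remarks}

The exceptional square classes contain the spinor exceptions, which were used in \cite{HK} to show that $P_{14}$ is not almost universal. They turn out to obstruct computation as well.

\begin{theorem}\label{thm:hard}
Let $r=p_1p_2$ be a sufficiently large product of distinct primes $p_1\equiv p_2\equiv5\pmod{12}$. Then $P_{14}(x,y,z)=(r^2-25)/8$ has an integral solution, and every such solution satisfies
\[
\gcd(12x-5,12y-5,12z-5)\in\{p_1,p_2\}.
\]
\end{theorem}

For example, $r=85$ gives $P_{14}(-5,-5,10)=900$ and the divisor $5$. An extension of Theorem \ref{thm:fixed} (1) to all $n$ would therefore factor all these $r$ in randomized polynomial time.

We next allow the form to be part of the input. The algorithm behind Theorem \ref{thm:fixed} waits until it meets the correct class by chance, and the number of classes is typically exponential in the length of the coefficients. A different algorithm steers directly to the correct class.

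\begin{theorem}\label{thm:varying}
There are an absolute constant $C$ and a bounded-error quantum algorithm with the following property. Suppose that $H\geq2$ bounds $q$, $n_q$, and the absolute values of the entries of $A$. If $n$ is not exceptional,
\[
Q(a)\equiv n\pmod{4qn_q},\qquad\text{and}\qquad \log n\geq C(\log H)^2,
\]
then the algorithm solves \eqref{eqn:main} in time polynomial in the length of $(A,a,q,n)$.
\end{theorem}

The congruence says that a solution at the primes dividing $q$ is supplied to sufficient precision. The quantum computer is used only for factoring and for computing in one ray class group.

A well-studied case is the quaternion embedding problem of isogeny-based cryptography. Given a maximal order in the quaternion algebra ramified at $p$ and $\infty$, one seeks an element generating a quadratic order of discriminant $-n$. Arpin, Clements, Dartois, Eriksen, Kutas, and Wesolowski \cite{Arpin} gave algorithms that are efficient for $n=O(p)$, and Eriksen and Leroux \cite{EL} reached $n=O(p^{4/3})$. We obtain a range at the other end.

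\begin{corollary}\label{cor:embedding}
There is an absolute constant $C'$ such that the quaternion embedding problem is solvable in quantum polynomial time for every maximal order and every fundamental discriminant $-n$ with $\log n\geq C'(\log p)^2$ and $p$ not split in $\Q(\sqrt{-n})$.
\end{corollary}

\begin{remarks}\leavevmode
\begin{enumerate}
\item Solutions exist as soon as $n\geq H^{O(1)}$, and Theorem \ref{thm:varying} does not reach this range. We also have no deterministic version of Theorem \ref{thm:fixed}.
\item Fixing one coordinate and solving a binary equation is standard \cite{RS,Arpin}. So is covering a class group by conjugating prime ideal factors, an idea that goes back to Bernays. Sardari \cite{Sardari} used the resulting subset sum problem to prove hardness. We instead choose the coordinate so that the subset sum problem is solved by a binary expansion.
\end{enumerate}
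\end{remarks}

Section \ref{sec:prelim} collects notation and quoted results. In Section \ref{sec:algebraic} we show that Dirichlet's construction finds every primitive representation with nearly its fair probability. Section \ref{sec:analytic} combines this with equidistribution to prove Theorems \ref{thm:polygonal} and \ref{thm:fixed}. Theorem \ref{thm:hard} is proved in Section \ref{sec:hard}, and Theorem \ref{thm:varying} and its corollary in Section \ref{sec:link}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Algebraic setup: lattices and quaternions}
Put $B(x,y)=x^TAy$. The \emph{content} of an integral vector is the greatest common divisor of its entries. We freely use the standard randomized polynomial-time algorithms for primality, square roots modulo primes, and lattices of rank at most three.

Let $\mathcal O$ be the even Clifford order of $(\Z^3,Q)$ and $\mathcal B=\mathcal O\otimes\Q$. We identify $\Q^3$ with the trace zero part of $\mathcal B$, so that $x^2=-\Delta Q(x)$. The group $G=SO(Q)$ is then the projective unit group of $\mathcal B$, acting by conjugation, and we denote the action by $gx$. For $p\nmid2\Delta$ we have $\mathcal O_p\cong M_2(\Z_p)$, with trace zero part $\Z_p^3$. The stabilizer $T_x$ of a vector of norm $n$ is the projective unit group of $\Q(x)\cong\Q(\sqrt{-n\Delta})$.

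Let $G^+\subset G(\A)$ be the kernel of the spinor norm, which is the reduced norm modulo squares. It contains $G(\R)$. For $p\nmid q$, let $\mathcal K_p$ be the image of $\mathcal O_p^\times$. For $p\mid q$, let $\mathcal K_p$ be an open subgroup of this image which preserves $\Z_p^3$ and acts trivially modulo $q$. Set
\[
\mathcal K:=\prod_p\mathcal K_p,\qquad \mathcal N:=G(\Q)\mathcal KG^+,\qquad \Gamma:=G(\A)/\mathcal N.
\]

\begin{lemma}\label{lem:spinor}
The group $\Gamma$ is a finite elementary abelian $2$-group. If $x\in\Z^3$ and $Q(x)$ is positive and not exceptional, then $T_x(\A)\mathcal N=G(\A)$.
\end{lemma}
\begin{proof}
The reduced norm identifies $G(\A)/G(\Q)G^+$ with $\A^\times/\Q^\times\A^{\times2}$. The characters of $\Gamma$ are thus idele class characters of order at most two which are unramified outside $q$. A nontrivial one that is trivial on $T_x(\A)$ is trivial on the norms from $\Q(x)$, so it is the character of this field. Then $\Q(x)$ is unramified outside $q$, and $Q(x)$ is exceptional.
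\end{proof}

For an imaginary quadratic field $K$ and a positive integer $F$, let $\Cl_F(K)$ be the ray class group modulo $F$. We have
\begin{equation}\label{eqn:ray}
|\Cl_F(K)|\leq F^2h_K\ll F^2\sqrt{|d_K|}\log|d_K|.
\end{equation}
If $\fa$ is a fractional ideal, $y_1\in\fa$, and $y_1\fa^{-1}$ is prime to $F$, then the integral ideals in the ray class of $y_1\fa^{-1}$ are exactly
\begin{equation}\label{eqn:rayclass}
y\fa^{-1},\qquad y\in y_1+F\fa.
\end{equation}

\subsection{Analytic setup: primes, torus orbits, and theta functions}
The following is \cite[Theorem 17.1]{Liu}, which extends the result of \cite{OAI} over $\Q$ and $\Q(\sqrt{-3})$. We need it only over $\Q$ and imaginary quadratic fields.

\begin{theorem}\label{thm:zerofree}
There is an absolute constant $\theta\in(1/2,1)$ such that no $L$-function of a finite order Hecke character of a number field vanishes in $\operatorname{Re}s>\theta$.
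\end{theorem}

In particular, the character $\chi_K$ of a quadratic field satisfies
\begin{equation}\label{eqn:L1}
L(1,\chi_K)\gg1/\log|d_K|.
\end{equation}

\begin{lemma}\label{lem:primes}
There is an absolute constant $C_0$ such that the following hold for every imaginary quadratic field $K$ and every $F\geq1$, with $D=|d_K|F^2$.
\begin{enumerate}
\item If $Z\geq D^{C_0}$, each class in $\Cl_F(K)$ contains $\gg Z/(|\Cl_F(K)|\log Z)$ primes of degree one and norm at most $Z$.
\item Let $\psi$ be a quadratic ray class character modulo $F'$ which is ramified at a prime not dividing $F$. If $Z\geq(D\log2F')^{C_0}$, the same bound holds for the primes with $\psi(\fp)=1$.
\item The group $\Cl_F(K)$ is generated by primes of norm at most $(2\log D)^{C_0}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a character $\chi$ modulo $FF'$, the explicit formula \cite[Chapter 5]{IK} and Theorem \ref{thm:zerofree} give
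\[
\sum_{\Nm\fp\leq Z,\ \deg\fp=1}\chi(\fp)\log\Nm\fp=\mathbf 1_{\chi\text{ principal}}\,Z+O\!\left(Z^\theta\log^2(DF'Z)\right).
\]
Taking $F'=1$, we obtain (1) by orthogonality. We also obtain (3), because a nontrivial character cannot equal $1$ at all the primes in question. For (2), insert the factor $(1+\psi)/2$ and note that $\chi\psi$ is nonprincipal for every character $\chi$ of $\Cl_F(K)$.
\end{proof}

For nonzero $x\in\Q^3$ and $g\in G(\A)$, let $\mu_{x,g}$ be the Haar probability measure on the orbit $G(\Q)T_x(\A)g$ in the compact space $G(\Q)\backslash G(\A)$. The associated quadratic order is $\mathfrak o_{x,g}=\Q(x)\cap g\widehat{\mathcal O}g^{-1}$. We use Duke's theorem in the form given by Einsiedler, Lindenstrauss, Michel, and Venkatesh \cite[Theorem 4.6]{ELMV}.

\begin{theorem}\label{thm:duke}
Along any sequence for which $|\operatorname{disc}\mathfrak o_{x,g}|\to\infty$, every weak limit of the measures $\mu_{x,g}$ is invariant under right translation by $G^+$.
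\end{theorem}

For varying forms we need a quantitative statement. Let $\sigma_\infty$ and $\sigma_p$ be the local densities of \eqref{eqn:main}.

\begin{lemma}\label{lem:count}
If $H\geq2$ bounds $q$, $n_q$, and the entries of $A$, and $n$ is not exceptional, then the number of solutions of \eqref{eqn:main} is
\[
\sigma_\infty\prod_p\sigma_p+O\!\left(H^{O(1)}n^{7/15}\right).
\]
\end{lemma}
\begin{proof}
The theta function of $a+q\Z^3$ has weight $3/2$ on $\Gamma_1(N)$, where $N\leq H^{O(1)}$ and $N$ has the same prime factors as $q$ \cite{Shimura73}. Its genus average has $n$th coefficient $\sigma_\infty\prod_p\sigma_p$, and the difference $f$ is a cusp form \cite{vdB,Shimura04,KK}.

The Weil representation is unitary. Hence every element of $\mathrm{SL}_2(\Z)$ takes the theta function of a coset in this genus to a combination of $H^{O(1)}$ theta functions of cosets inside the dual lattice, with coefficients of modulus at most $1$. Nonzero dual vectors have norm at least $H^{-O(1)}$, and the constant terms cancel in $f$. Every translate of $f$ is therefore $\ll H^{O(1)}\exp(-H^{-O(1)}\operatorname{Im}\tau)$ for $\operatorname{Im}\tau\geq1/2$. It follows that the Petersson norm of $f$ is at most $H^{O(1)}$.

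Decompose $f$ by characters modulo $N$. Unary theta functions of level $N$ are supported on exceptional integers, so they may be discarded. For an orthonormal basis of their orthogonal complement, with any character, Waibel's bound \cite[Theorem 1]{Waibel} gives
\[
\sum_j|a_j(n)|^2\ll_\varepsilon n^{1/2}\left(n^{3/7}+(n_qN)^{1/2}\right)(nN)^\varepsilon.
\]
The claim follows from Cauchy--Schwarz, since $13/28<7/15$.
\end{proof}

\section{Algebraic approach: Dirichlet's construction}\label{sec:algebraic}

In this section $Q$ is fixed and implied constants may depend on it. Dirichlet proved the three squares theorem by using an auxiliary prime to write down a Gram matrix with first entry $n$. We show that each primitive representation by $Q$ arises from many such primes.

\begin{proposition}\label{prop:sample}
There is a randomized algorithm, with expected running time $(\log n)^{O(1)}$, which returns a list of $O(1)$ solutions of $Q(x)=n$. For sufficiently large $n$, every primitive solution belongs to the list with probability $\gg n^{-1/2}(\log n)^{-2}$.
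\end{proposition}

Let $x$ be a primitive solution and write $B(x,\Z^3)=e\Z$ with $e>0$. Then $e$ divides both $n$ and $\Delta$. The lattice $\Lambda:=\Z^3/\Z x$ carries the positive definite form
\[
\varphi(y):=nQ(y)-B(x,y)^2,
\]
which has an integral Gram matrix of determinant $n\Delta$. The map $B(x,\cdot)$ induces a surjection $\Lambda\to e\Z/n\Z$, whose kernel we call $\Lambda_1$.

\begin{lemma}\label{lem:y0}
There is $j\geq1$, depending only on $Q$, and $y_0\in\Lambda$ with $B(x,y_0)\equiv e\pmod n$, such that $y_0\notin p\Lambda$ and $\ord_p\varphi(y_0)<j$ for all $p\mid2\Delta$.
\end{lemma}
\begin{proof}
By the Chinese remainder theorem, we may work over $\Z_p$ for one prime $p\mid2\Delta$. The congruence has a primitive solution $y$. Indeed, if $p\mid n/e$ then all its solutions are primitive, and otherwise it imposes no condition.

If $\ord_pn>2\ord_pe$, then $\ord_p\varphi(y)=2\ord_pe$, which is bounded. Otherwise $\ord_pn$ is bounded, and so is the valuation of the determinant of $p\Lambda_1$. This lattice then contains a vector $u$ with $\ord_p\varphi(u)$ bounded. Since
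\[
\varphi(y+u)+\varphi(y-u)-2\varphi(y)=2\varphi(u),
\]
one of $y$ and $y\pm u$ is suitable.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sample}]
Put $W=(2\Delta)^j$ and $Y=n^{C_1}$, where $C_1$ is a sufficiently large integer constant. The algorithm chooses $k$ uniformly from $\{1,\dots,Y\}$. For all positive $e\mid\Delta$ and $d\mid W$, it tests whether $\ell=(nk-e^2)/d$ is a prime not dividing $2n\Delta$. If so, it computes the at most $2d$ solutions $s\in[0,d\ell)$ of $ns^2\equiv-\Delta\pmod{d\ell}$ and forms
\begin{equation}\label{eqn:gram}
A'=\begin{pmatrix}n&e&0\\e&k&s\\0&s&(\Delta+ns^2)/(d\ell)\end{pmatrix}.
\end{equation}
The leading minors of $A'$ are $n$, $d\ell$, and $\Delta$, so $A'$ is positive definite. By lattice reduction, the algorithm finds all $S\in\mathrm{GL}_3(\Z)$ with $S^TAS=A'$, and it returns their first columns. The running time and the length of the list are as claimed.

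Now fix a primitive solution $x$, with $e$, $\Lambda$, and $y_0$ as above. Put
\[
\Lambda':=\Lambda_1\cap W\Lambda,\qquad\mathcal C:=y_0+\Lambda'.
\]
Identify $\Lambda\otimes\Q$ with $K=\Q(\sqrt{-n\Delta})$ so that $\varphi=\lambda\Nm$ for a positive rational number $\lambda$. Let $\fa$ be the fractional $\mathcal O_K$-ideal generated by $\mathcal C$, and let $d=\lambda\Nm\fa$. Then
\begin{equation}\label{eqn:phi}
\varphi(y)=d\,\Nm(y\fa^{-1})\qquad(y\in\mathcal C).
\end{equation}

We determine $\fa$ locally, using that $y/y_0$ has norm $\varphi(y)/\varphi(y_0)$ and trace $2\varphi(y,y_0)/\varphi(y_0)$. Let $y\in\mathcal C$. If $p\mid2\Delta$, then $(y-y_0)/y_0$ has trace divisible by $p$ and norm divisible by $p^2$, so $y/y_0\in1+p\mathcal O_{K,p}$. If $p\mid n$ and $p\nmid2\Delta$, then $\varphi(y)\equiv\varphi(y_0)\equiv-e^2\not\equiv0\pmod p$, and again $y/y_0$ is a unit. In both cases every $y\in\mathcal C$ generates $\fa_p$. If $p\nmid2n\Delta$, then $\Lambda'_p=\Lambda_p$ is unimodular, and hence equals $y_1\mathcal O_{K,p}$ for any of its vectors $y_1$ with $\varphi(y_1)$ a unit. Thus $\fa_p=\Lambda'_p$.

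It follows that $d=\prod_{p\mid2\Delta}p^{\ord_p\varphi(y_0)}$ divides $W$, and that $y\fa^{-1}$ is prime to $2n\Delta$ for every $y\in\mathcal C$. Moreover, all prime factors of $F:=[\fa:\Lambda']$ divide $2n\Delta$. Comparing determinants gives
\[
F^2d^2|d_K|=4[\Lambda:\Lambda']^2n\Delta\ll n^3.
\]

The set $\mathcal C$ is a union of $F$ classes modulo $F\fa$. Since $K$ has at most six units, \eqref{eqn:rayclass} shows that the ideals $y\fa^{-1}$ with $y\in\mathcal C$ fill at least $F/6$ ray classes modulo $F$. Apply Lemma \ref{lem:primes} (1) with $Z=nY/(2d)$. By \eqref{eqn:ray} and \eqref{eqn:phi}, the number of rational primes $\ell\leq Z$ with $d\ell\in\varphi(\mathcal C)$ is
\begin{equation}\label{eqn:manyk}
\gg\frac{Z}{F\sqrt{|d_K|}(\log n)^2}\gg\frac{Y}{\sqrt n(\log n)^2}.
\end{equation}

Take such an $\ell$, and $y\in\mathcal C$ with $\varphi(y)=d\ell$. The vector $y$ is primitive at $p\mid2\Delta$ by construction, and at every other $p$ because $p^2\nmid d\ell$. Lift it to $\Z^3$ so that $B(x,y)=e$, and complete $x,y$ to a basis $x,y,w$. Subtracting a multiple of $y$ from $w$, we may assume that $B(x,w)=0$. Adding $ny-ex$ to $w$ preserves this condition and increases $B(y,w)$ by $d\ell$, so we may also assume that $0\leq B(y,w)<d\ell$. The Gram matrix of this basis has determinant $\Delta$. It is therefore \eqref{eqn:gram}, with $k=(d\ell+e^2)/n\leq Y$, and the algorithm returns $x$ when it chooses this $k$. Distinct primes give distinct $k$, so \eqref{eqn:manyk} completes the proof.
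\end{proof}

\section{Analytic approach: fixed polynomials}\label{sec:analytic}

We now fix $Q$ and $q$. The next proposition says that a primitive representation by the spinor genus forces enough representations by the coset itself for Proposition \ref{prop:sample} to find one.

\begin{proposition}\label{prop:many}
Let $\Omega\subset\R^3$ be a nonempty open cone. There is $n_0$ with the following property. Suppose that $x\in\Q^3$, that $Q(x)=n\geq n_0$, and that for some $g\in\mathcal N$ the finite part of $g^{-1}x$ is a primitive vector of $\widehat\Z^3$ congruent to $a$ modulo $q$. Then \eqref{eqn:main} has $\gg_{Q,q,\Omega}\sqrt n(\log n)^{-2}$ primitive solutions in $\Omega$.
\end{proposition}
\begin{proof}
Fix a nonzero $v\in\Omega$. As $G(\R)\subset\mathcal N$, we may assume that $g_\infty^{-1}x$ is a positive multiple of $v$. Consider the open neighborhood of the identity
\[
\mathcal U:=\{u\in G(\R):uv\in\Omega\}\times\mathcal K.
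\]
If $t\in T_x(\A)$ and $tg=\gamma u$ with $\gamma\in G(\Q)$ and $u\in\mathcal U$, then $\gamma^{-1}x=ug^{-1}x$ is a primitive solution of \eqref{eqn:main} in $\Omega$.

Since $g_p^{-1}x$ is primitive and has square $-n\Delta$, the order $\mathfrak o=\mathfrak o_{x,g}$ agrees with $\Z[\sqrt{-n\Delta}]$ at $p\nmid2\Delta$. At the other primes the two are commensurable with bounded indices. Hence $|\operatorname{disc}\mathfrak o|\asymp n$.

We claim that $\mu_{x,g}(G(\Q)\mathcal U)\gg1$ for large $n$. The set $G(\Q)\backslash\mathcal N$ is open and compact. It has $\mu_{x,g}$-measure at least $1/|\Gamma|$, because $g\in\mathcal N$ and $T_x(\A)\cap\mathcal N$ has index at most $|\Gamma|$ in $T_x(\A)$. It is covered by the translates $G(\Q)\mathcal Uh$ with $h\in G^+$, and so by a fixed number $J$ of them. By Theorem \ref{thm:duke}, every weak limit as $n\to\infty$ gives the open set $G(\Q)\mathcal U$ measure at least $1/(J|\Gamma|)$. This proves the claim.

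Suppose that $t_1g=\gamma_1u_1$ and $t_2g=\gamma_2u_2$ give the same solution. Then $\gamma_2\gamma_1^{-1}\in T_x(\Q)$, so $t_1$ and $t_2$ lie in the same coset of
\[
T_x(\Q)T_x(\R)\left(T_x(\A_f)\cap g\mathcal Kg^{-1}\right).
\]
The quotient of $T_x(\A)$ by this subgroup maps onto $\operatorname{Pic}(\mathfrak o)$. There are therefore $\gg|\operatorname{Pic}(\mathfrak o)|$ distinct solutions. The class number formula for orders and \eqref{eqn:L1} give $|\operatorname{Pic}(\mathfrak o)|\gg\sqrt n(\log n)^{-2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fixed}]
We first list some positive integers $c$ with $c^2\mid n$. In case (1), the list consists of those composed of primes dividing $q$. In case (2), we also allow an additional squarefree factor that is prime to $q$ and has at most $\log_2|\Gamma|$ prime factors. In both cases the list can be computed in polynomial time.

Take $n_0$ large enough for Proposition \ref{prop:sample} and for Proposition \ref{prop:many} with $\Omega=\R^3$. One round of the algorithm treats every $c$ in the list. If $n/c^2<n_0$, it enumerates all solutions of $Q(y)=n/c^2$. Otherwise it applies Proposition \ref{prop:sample} to $n/c^2$. It stops if some $cy$ solves \eqref{eqn:main}. We show that each round succeeds with probability $\gg(\log2n)^{-4}$.

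Let $x$ be a solution. Write its content as $c_1c_2$, where $c_1$ is composed of primes dividing $q$ and $c_2$ is prime to $q$. Suppose that $p^k\,\|\,c_2$ with $k\geq1$. The matrix $p^{-k}x$ is nonscalar modulo $p$, so it is conjugate under $\mathrm{GL}_2(\Z_p)$ to $\left(\begin{smallmatrix}0&1\\ *&0\end{smallmatrix}\right)$. A further conjugation by $\operatorname{diag}(p^i,1)$, with $0\leq i\leq k$, produces $g_p$ such that $g_p^{-1}x$ has content $p^{k-i}$. The class of $g_p$ in $\Gamma$ is $[p]^i$, where $[p]$ is the class of $\operatorname{diag}(p,1)\in G(\Q_p)$.

Extend $[\,\cdot\,]$ multiplicatively. For each $c_3\mid c_2$, we have found $g\in G(\A)$ of class $[c_2/c_3]$, trivial at the primes dividing $q$, such that $g^{-1}x/(c_1c_3)$ is primitive at every prime. In case (1), take $c_3=1$. By Lemma \ref{lem:spinor}, left multiplication by an element of $T_x(\A)$ moves $g$ into $\mathcal N$ without changing $g^{-1}x$. In case (2), choose a basis for the span of the $[p]$ with $p\mid c_2$ from among these classes. This gives a squarefree $c_3\mid c_2$ with at most $\log_2|\Gamma|$ prime factors and $[c_3]=[c_2]$. Again $g\in\mathcal N$.

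The integer $c=c_1c_3$ is in our list. If $n/c^2<n_0$, the algorithm finds $x/c$. Otherwise Proposition \ref{prop:many} gives $\gg\sqrt{n/c^2}\,(\log n)^{-2}$ primitive vectors $y\equiv x/c\pmod q$ of norm $n/c^2$, and $cy$ solves \eqref{eqn:main} for each of them. The list returned by Proposition \ref{prop:sample} has bounded length, so it contains one of these vectors with probability $\gg(\log n)^{-4}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:polygonal}]
Put $q=2(m-2)$ and $X_i=qx_i-(m-4)$. The equation becomes
\[
X_1^2+X_2^2+X_3^2=n':=8(m-2)n+3(m-4)^2,
\]
and it is solvable for large $n$ by \cite[Theorem 1.1]{HK}. If $m$ is odd, then $n'$ is prime to $q$ and congruent to $3$ modulo $8$. If $m\equiv2\pmod4$, the same is true of $n'/4$. Thus $n'$ is not exceptional, and $c\leq2$ in the preceding proof. For large $n$ we may therefore use Proposition \ref{prop:many} there with $\Omega$ the positive octant. Finally, $X_i>0$ implies that $x_i\geq0$.
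\end{proof}

\section{Spinor exceptions and factoring}\label{sec:hard}

The following lemma extends \cite[Theorem 5.2 (1)]{HK} from primes to composite numbers. Its proof is an elementary argument of the kind used by Jones and Pall \cite{JP}.

\begin{lemma}\label{lem:imprimitive}
If $r\equiv1\pmod{12}$ is positive, then $X_1^2+X_2^2+X_3^2=3r^2$ has no primitive solution with all $X_i\equiv5\pmod{12}$.
\end{lemma}
\begin{proof}
Write $X_i=5+12u_i$ and $\sigma=u_1+u_2+u_3$, so that $X_1+X_2+X_3=3s$ with $s=5+4\sigma$. Let $\omega$ be a primitive cube root of unity and $\eta=u_1+u_2\omega+u_3\omega^2$. The identity $3\sum X_i^2-(\sum X_i)^2=\sum_{i<j}(X_i-X_j)^2$ gives
\begin{equation}\label{eqn:factor}
(r-s)(r+s)=32\,\Nm\eta.
\end{equation}
If $\eta=0$, then $X_i=\pm r\not\equiv5\pmod{12}$. Hence both factors on the left are positive. Modulo $3$, equation \eqref{eqn:factor} reads $-(1+\sigma)\sigma\equiv2\sigma^2$. This forces $3\mid\sigma$, so that $r-s\equiv2\pmod3$.

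Primes congruent to $2$ modulo $3$ are inert in $\Z[\omega]$, and so divide $\Nm\eta$ to an even power. As $r+s\equiv2\pmod4$, the valuation $\ord_2(r-s)$ is even. Some odd prime $p\equiv2\pmod3$ must therefore divide $r-s$ to an odd power. By \eqref{eqn:factor}, it divides $r+s$ and $\eta$ as well. Then $p\mid s$ and $X_1\equiv X_2\equiv X_3\pmod p$, so $p$ divides every $X_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hard}]
The substitution $(X_1,X_2,X_3)=(5-12x,5-12y,5-12z)$ gives the equation of Lemma \ref{lem:imprimitive}. The content of a solution divides $r$ and exceeds $1$. It is not $r$, since $\pm r\not\equiv5\pmod{12}$. Hence it is $p_1$ or $p_2$.

For existence, assume that $p_2>p_1$ and write $p_2=u^2+v^2$ with $u$ odd and $v$ even. Note that $3\nmid uv$. The vector
\[
w=(u^2-v^2-2uv,\ u^2-v^2+2uv,\ p_2)
\]
is primitive of norm $3p_2^2$. All its entries are $1$ modulo $4$. Modulo $3$, two of them are $-1$ and the other is $1$. Let $g$ change the signs of those two entries at the prime $3$ and be trivial elsewhere. This rotation is conjugation by a Hamilton quaternion of norm one, so $g\in G^+$. For large $p_2$, Proposition \ref{prop:many} yields $w'\equiv(1,1,1)\pmod{12}$ of norm $3p_2^2$. Then $(X_1,X_2,X_3)=p_1w'$ is a solution.
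\end{proof}

\section{Linking the two approaches: varying polynomials}\label{sec:link}

We keep the hypotheses of Theorem \ref{thm:varying} and put $H_1=H\log n$. All implied constants are now absolute. Fixing the third coordinate turns \eqref{eqn:main} into a norm equation with a ray class condition. We choose this coordinate so that the norm is divisible by primes that let us adjust the ray class. Lemma \ref{lem:count} then shows that enough such choices remain.

\subsection{Reduction to a norm equation}
Let $q'=4qn_q$. Reduce $a$ modulo $q'$ and choose a basis $e_1,e_2,e_3$ of $\Z^3$, with entries of size $H^{O(1)}$, such that $a$ is a multiple of $e_1$. Put
\[
\alpha=Q(e_1),\qquad\delta=Q(e_1)Q(e_2)-B(e_1,e_2)^2.
\]

We first arrange that $\alpha\delta$ is prime to $n/n_q$. Modulo any $p\nmid q$, the polynomial $Q(e_1+jq'e_3)$ in $j$ is nonzero, because $Q$ has no totally isotropic plane. It thus has at most two roots. By the fundamental lemma of sieve theory \cite[Chapter 6]{IK}, there is an absolute $\kappa>0$ such that $\gg J(\log J)^{-2}$ integers $j\leq J$ avoid the roots modulo all the prime divisors $p\leq J^\kappa$ of $n/n_q$. The larger prime divisors exclude $O(J^{1-\kappa}\log n)$ integers. Hence some $j\leq(\log n)^{O(1)}$ avoids all the roots. We replace $e_1$ by $e_1+jq'e_3$, and $a$ by the corresponding multiple, which leaves $a$ unchanged modulo $q'$. Replacing $e_2$ by $e_2+je_3$ makes $\delta$ a quadratic polynomial in $j$ of discriminant $-4\alpha\Delta$, and the same argument applies to it.

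Write $A$ in the new basis, so that its entries have size $H_1^{O(1)}$. Let $E=\Q(\sqrt{-\delta})$ and
\[
\xi(x):=\delta x_2+(A_{11}A_{23}-A_{12}A_{13})x_3+\sqrt{-\delta}\,(A_{11}x_1+A_{12}x_2+A_{13}x_3).
\]
Completing the square twice shows that $Q(x)=n$ is equivalent to
\begin{equation}\label{eqn:norm}
\Nm\xi(x)=R(x_3),\qquad R(z):=\alpha(\delta n-\Delta z^2).
\end{equation}
The map $x\mapsto(\xi(x),x_3)$ embeds $\Z^3$ in $\mathcal O_E\oplus\Z$ with index $I=\alpha\delta[\mathcal O_E:\Z[\sqrt{-\delta}]]$. Put $F=qI$. Then $F$ is prime to $n/n_q$, and $d_E\mid4F$.

Factor $F$. For each $p\mid F$ we construct a solution $x_p\in\Z_p^3$ of \eqref{eqn:main}.
\begin{enumerate}
\item If $p\mid q$, then $n/Q(a)=u^2$ with $u\in1+q\Z_p$. Take $x_p=ua$, whose third coordinate is $0$.
\item If $p\nmid q\delta$, then $Q$ is unimodular on $\Z_pe_1+\Z_pe_2$ and represents the unit $n$ there. Take $x_p$ in this plane.
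\item If $p\nmid q$ and $p\mid\delta$, take $v\in\Z e_1+\Z e_2$ spanning the radical of this plane modulo $p$. Then $B(v,e_3)$ is a unit, so Hensel's lemma solves $Q(e_3+tv)=n$. Take $x_p=e_3+tv$.
\end{enumerate}
These vectors can be computed to any given precision in randomized polynomial time. By \eqref{eqn:norm},
\[
R_0:=\prod_{p\mid F}p^{\ord_p\Nm\xi(x_p)}
\]
is a multiple of $n_q$ and a divisor of $\alpha\delta n_q$. Choose $(\xi_0,z_0)\in\mathcal O_E\oplus\Z$ congruent modulo $4FR_0$ to the image of $x_p$ at each $p\mid F$. Then $\xi_0\mathcal O_E=\mathfrak r\fb_0$, where $\Nm\mathfrak r=R_0$ and $\fb_0$ is prime to $F$. We abbreviate $\Cl=\Cl_F(E)$.

\begin{lemma}\label{lem:genus}
Let $z\equiv z_0\pmod{4FR_0}$, and let $\fb$ be an integral ideal of norm $R(z)/R_0>0$. Then $\fb$ is prime to $F$, and the following hold.
\begin{enumerate}
\item We have $[\fb_0\fb^{-1}]=h/\bar h$ for some $h\in\Cl$.
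\item If $[\fb]=[\fb_0]$, then a solution of \eqref{eqn:main} can be computed from $z$ and $\fb$ in polynomial time.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $R(z)\equiv\Nm\xi_0\pmod{4FR_0}$, we have $\Nm\fb\equiv\Nm\fb_0\pmod{4F}$.

(1) The positive rational number $\rho=\Nm(\fb_0\fb^{-1})$ is a local norm at every $p\nmid F$, because these primes are unramified. For $p\mid F$, it is the square of some $u_p\in1+F\Z_p$. By Hasse's norm theorem, $\rho=\Nm\beta$ for some $\beta\in E$. By Hilbert's Theorem 90 and weak approximation, we may multiply $\beta$ by an element of norm one to bring it close to $u_p$ at every $p\mid F$. Then $(\beta)$ is trivial in $\Cl$. The ideal $\fb_0\fb^{-1}\beta^{-1}$ is prime to $F$ and has norm one, so it equals $\mathfrak c/\bar{\mathfrak c}$ with $\mathfrak c$ prime to $F$.

(2) The ideal $\mathfrak r\fb$ has a generator $\xi\equiv\xi_0\pmod F$. We find it by reducing this lattice and trying the units. Let $x\in\Q^3$ correspond to $(\xi,z)$. Then $Q(x)=n$ by \eqref{eqn:norm}. As $F=qI$, we have $x\in x_p+q\Z_p^3$ for $p\mid F$, and $x\in\Z_p^3$ for all other $p$. Thus $x$ solves \eqref{eqn:main}.
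\end{proof}

\subsection{Primes that adjust the ray class}
Elements of $\Cl$ have canonical encodings that are computable in polynomial time. Namely, write an integral ideal as $\beta\mathfrak c$, with $\mathfrak c$ the ideal attached to the reduced form in its class, and record $\mathfrak c$ together with $\beta$ modulo $F\mathfrak c^{-1}$, up to units. Lemma \ref{lem:primes} (3) supplies generators. The quantum algorithms for finite abelian groups \cite{Shor,CM} therefore decompose $\Cl$ into cyclic factors, and compute coordinates in this decomposition, in polynomial time.

For each cyclic factor $\langle h\rangle$, list the elements $h^{2^i}$ with $i\geq0$ and $2^i<|\langle h\rangle|$. This gives classes $h_1,\dots,h_k$, with $k\leq2\log_2|\Cl|\ll\log H_1$. Every element of $\Cl$ is the product of a subfamily, which is read off from the binary digits of its coordinates.

We next find primes $\fp_i\in h_i$ of degree one, with distinct norms $p_i$, such that
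\begin{equation}\label{eqn:steer}
p_i\leq Z:=H_1^{C_2},\qquad\left(\frac{-n\Delta}{p_i}\right)=1,
\end{equation}
where $C_2$ is a large absolute constant. Since $n$ is not exceptional, some prime divides $n/n_q$ to an odd power. This prime does not divide $F$, and the character $\psi(\fp)=\big(\frac{-n\Delta}{\Nm\fp}\big)$ is ramified above it. Lemma \ref{lem:primes} (2) thus gives $\gg Z/(|\Cl|\log Z)$ suitable primes in each class. By \eqref{eqn:rayclass}, the ideals of norm at most $Z$ in a class correspond to the $\asymp Z/(F^2\sqrt{|d_E|})$ points of a planar lattice coset in a disc. We can sample these uniformly, and by \eqref{eqn:ray} a proportion $\gg(\log H_1)^{-2}$ of them are suitable. Random trials therefore find the $\fp_i$ in expected polynomial time.

Put $M=p_1\cdots p_k$. Both $-\delta$ and $-n\Delta$ are nonzero squares modulo $p_i$, so $R$ has a simple root modulo $p_i$. We adjust $z_0$ within its class modulo $4FR_0$ so that $p_i\,\|\,R(z_0)$ for all $i$, and define
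\[
U:=4FR_0M^2,\qquad P(t):=\frac{R(z_0+Ut)}{R_0M}\in\Z[t].
\]
The values of $P$ are prime to $U$ and constant modulo $4FM$. By \eqref{eqn:steer},
\[
\log U\ll(\log H_1)^2\ll(\log H)^2+(\log\log n)^2.
\]
For any absolute $\varepsilon>0$, a sufficiently large choice of $C$ in Theorem \ref{thm:varying} therefore ensures that $n$ is large and $U\leq n^\varepsilon$.

\subsection{Choosing the third coordinate}
The real numbers $t$ with $P(t)>0$ form an interval of length $2X$, where $X=U^{-1}\sqrt{\delta n/\Delta}$.

\begin{proposition}\label{prop:norms}
There are $\gg X(\log n)^{-O(1)}$ integers $t$ for which $P(t)$ is the norm of a nonzero integral ideal of $E$.
\end{proposition}
\begin{proof}
Let $r_E(N)$ count the integral ideals of norm $N$. Then
\begin{equation}\label{eqn:first}
|\mathcal O_E^\times|\sum_{P(t)>0}r_E(P(t))=\sum_b\#\{(u,v,t)\in\Z^3:b(u,v)=P(t)\},
\end{equation}
where $b$ runs over the $h_E$ reduced positive binary forms of discriminant $d_E$. The equation on the right may be written as
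\[
2R_0M\,b(u,v)+2\alpha\Delta z^2=2\alpha\delta n,\qquad z\equiv z_0\pmod U.
\]
The form on the left has coefficients of size $U^{O(1)}$, and the prime factors of its determinant divide $U$. The part of $2\alpha\delta n$ prime to $U$ is the nonsquare $n/n_q$, and the remaining part is at most $U^{O(1)}$. After splitting into $U^{O(1)}$ residue classes, Lemma \ref{lem:count} evaluates \eqref{eqn:first} with a total error $O(U^{O(1)}n^{7/15})$.

By the product formula, we may compute the main term from the local densities of $b(u,v)=P(t)$. The real density is $4\pi X/\sqrt{|d_E|}$. If $p\mid U$, then $P(t)$ is a $p$-adic unit of constant square class. For $p\nmid d_E$ the density is then $1-\chi_E(p)/p$. For $p\mid d_E$ it is $2$ if $b$ represents this class over $\Z_p$, and $0$ otherwise.

We have $MP(t)\equiv\Nm\fb_0\pmod{4F}$, and $M$ is a product of split primes, so $\chi_E(P(t))=1$. By genus theory, exactly one genus of forms $b$ satisfies the conditions at all $p\mid d_E$. If there are $\nu$ such primes, this genus has $2^{1-\nu}h_E$ classes, and each receives the factor $2^\nu$.

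For $p\nmid U$ the ternary form is unimodular. Writing $K=\Q(\sqrt{-n\Delta})$, its density is $1+\chi_K(p)/p$ if $p\nmid n$, and at least $1-p^{-2}$ if $p\mid n$. By \eqref{eqn:L1}, the main terms add up to
\[
\gg X\,L(1,\chi_E)L(1,\chi_K)\prod_{p\mid nU}\left(1-\frac1p\right)^2\gg\frac{X}{(\log n)^3}.
\]
Since $U\leq n^\varepsilon$, the error is negligible for small $\varepsilon$.

For the second moment, we use $r_E\leq\tau$ and the inequality $\tau(N)^2\ll\sum_{d\mid N,\,d\leq N^{1/4}}\tau(d)^8$ of Landreau \cite{Landreau}. Let $\varrho(d)$ count the roots of $P$ modulo $d$. Then $\varrho(p^i)=0$ for $p\mid U$, and $\varrho(p^i)\leq2p^{\lfloor i/2\rfloor}$ otherwise. Since $P(t)^{1/4}\leq X$, we obtain
\[
\sum_{P(t)>0}r_E(P(t))^2\ll X\sum_{d\leq X}\frac{\tau(d)^8\varrho(d)}{d}\ll X\prod_{p\leq X}\left(1+\frac{O(1)}p\right)\ll X(\log n)^{O(1)}.
\]
Cauchy--Schwarz now gives the result.
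\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:varying}]
Compute the data above. Choose a random integer $t$ with $P(t)>0$, factor $P(t)$ by Shor's algorithm, and construct an integral ideal $\mathfrak d$ of norm $P(t)$ if one exists. By Proposition \ref{prop:norms}, $(\log n)^{O(1)}$ trials suffice with high probability. Put $z=z_0+Ut$ and $\fb=\mathfrak d\,\bar\fp_1\cdots\bar\fp_k$, an ideal of norm $R(z)/R_0$.

By Lemma \ref{lem:genus} (1), the equation $h/\bar h=[\fb_0\fb^{-1}]$ has a solution $h\in\Cl$. In coordinates it is a system of linear congruences, which we solve. The binary digits of the coordinates of $h$ give a set $\mathcal J$ with $h=\prod_{i\in\mathcal J}h_i$. Then
\[
\fb':=\mathfrak d\prod_{i\in\mathcal J}\fp_i\prod_{i\notin\mathcal J}\bar\fp_i
\]
has the same norm as $\fb$, and $[\fb']=[\fb]h/\bar h=[\fb_0]$. Lemma \ref{lem:genus} (2) produces a solution.
\end{proof}

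\begin{proof}[Proof of Corollary \ref{cor:embedding}]
Let $\mathcal M$ be the maximal order, and let $Q$ be the reduced norm on the Gross lattice $\{2\beta-\operatorname{tr}\beta:\beta\in\mathcal M\}$. It has an integral Gram matrix of determinant $4p^2$, whose entries are $O(p^2)$ after lattice reduction. A vector $2\beta-\operatorname{tr}\beta$ has norm $n$ exactly when $\Z[\beta]$ has discriminant $-n$.

Take $q=8p^2$. As $-n$ is fundamental, $n_q\leq8p$ and $n/n_q$ is squarefree, so $n$ is not exceptional in the stated range. Since $p$ does not split, the quadratic order embeds in every completion of $\mathcal M$. The congruence $Q(a)\equiv n\pmod{4qn_q}$ is therefore solvable, and a solution can be found in randomized polynomial time by \cite{DH}. Theorem \ref{thm:varying} now applies with $H=O(p^2)$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Arpin} S. Arpin, J. Clements, P. Dartois, J. K. Eriksen, P. Kutas, and B. Wesolowski, \emph{Finding orientations of supersingular elliptic curves and quaternion orders}, Des. Codes Cryptogr. \textbf{92} (2024).
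\bibitem{vdB} F. van der Blij, \emph{On the theory of quadratic forms}, Ann. of Math. \textbf{50} (1949), 875--883.
\bibitem{CM} K. Cheung and M. Mosca, \emph{Decomposing finite abelian groups}, Quantum Inf. Comput. \textbf{1} (2001), 26--32.
\bibitem{DH} C. Dubey and T. Holenstein, \emph{Sampling a uniform random solution of a quadratic equation modulo $p^k$}, arXiv:1404.0281.
\bibitem{Duke} W. Duke, \emph{Hyperbolic distribution problems and half-integral weight Maass forms}, Invent. Math. \textbf{92} (1988), 73--90.
\bibitem{DSP} W. Duke and R. Schulze-Pillot, \emph{Representation of integers by positive ternary quadratic forms and equidistribution of lattice points on ellipsoids}, Invent. Math. \textbf{99} (1990), 49--57.
\bibitem{ELMV} M. Einsiedler, E. Lindenstrauss, P. Michel, and A. Venkatesh, \emph{Distribution of periodic torus orbits and Duke's theorem for cubic fields}, Ann. of Math. \textbf{173} (2011), 815--885.
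\bibitem{EL} J. K. Eriksen and A. Leroux, \emph{Computing orientations from the endomorphism ring of supersingular curves and applications}, IACR Commun. Cryptol. \textbf{1} (2024), no. 3.
\bibitem{HK} A. Haensch and B. Kane, \emph{Almost universal ternary sums of polygonal numbers}, Res. Number Theory \textbf{4} (2018), Article 4.
\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.
\bibitem{JP} B. Jones and G. Pall, \emph{Regular and semi-regular positive ternary quadratic forms}, Acta Math. \textbf{70} (1939), 165--191.
\bibitem{KK} B. Kane and D. Kim, \emph{Theta series of ternary quadratic lattice cosets}, arXiv:2211.03987.
\bibitem{Landreau} B. Landreau, \emph{A new proof of a theorem of van der Corput}, Bull. London Math. Soc. \textbf{21} (1989), 366--368.
\bibitem{Liu} B. Liu, \emph{Zero-free half-planes for Hecke $L$-functions over number fields and Quasi-Riemann Hypothesis}, arXiv:2610.26835.
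\bibitem{Mamah} M. Mamah, \emph{Computing quaternion embeddings and endomorphism rings of supersingular oriented elliptic curves}, Cryptology ePrint Archive, 2025/186.
\bibitem{OAI} OpenAI, \emph{The Quasi-Riemann Hypothesis}, preprint, 2026, github.com/openai/math.
\bibitem{PS} P. Pollack and P. Schorn, \emph{Dirichlet's proof of the three-square theorem: an algorithmic perspective}, Math. Comp. \textbf{88} (2019), 1007--1019.
\bibitem{RS} M. Rabin and J. Shallit, \emph{Randomized algorithms in number theory}, Comm. Pure Appl. Math. \textbf{39} (1986), S239--S256.
\bibitem{Sardari} N. T. Sardari, \emph{Complexity of strong approximation on the sphere}, Int. Math. Res. Not. (2021).
\bibitem{Shimura73} G. Shimura, \emph{On modular forms of half integral weight}, Ann. of Math. \textbf{97} (1973), 440--481.
\bibitem{Shimura04} G. Shimura, \emph{Inhomogeneous quadratic forms and triangular numbers}, Amer. J. Math. \textbf{126} (2004), 191--214.
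\bibitem{Shor} P. Shor, \emph{Polynomial-time algorithms for prime factorization and discrete logarithms on a quantum computer}, SIAM J. Comput. \textbf{26} (1997), 1484--1509.
\bibitem{Waibel} F. Waibel, \emph{Fourier coefficients of half-integral weight cusp forms and Waring's problem}, arXiv:1706.09320.
\end{thebibliography}
\end{document}
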